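# Orthogonal double covers of large complete graphs by paths, cycles and trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every sufficiently large $n$ the complete graph $K_n$ has an orthogonal double cover by Hamiltonian paths, and we solve Hering's problem on directed $(n-1)$-cycles for every sufficiently large $n$. More generally, we prove the Gronau–Mullin–Rosa conjecture for a class of trees that contains all large trees of bounded degree and almost all labelled trees.

## 1. Introduction

An *orthogonal double cover* (ODC) of $K_n$ by a graph $F$ is a family of $n$ copies of $F$ in $K_n$, called *pages*, such that every edge lies in exactly two pages and any two pages share exactly one edge. We consider three long-standing existence problems; see the survey [8].

**Cycles.** Hering [11] asked when the complete digraph on $n$ vertices decomposes into $n$ directed $(n-1)$-cycles, any two of which share exactly one undirected edge. Prime powers $n\ge4$ are classical. For the weaker, undirected problem, further families are known. These include $n=p+1$ for large primes $p$, by Bey, Hartmann, Leck and Leck [4], and $n=4m,16m$ whenever $K_m$ has an ODC by Hamiltonian paths (see [17]).

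**Hamiltonian paths.** This problem goes back to Heinrich and Nonay [10]. The known orders include certain prime powers (Anderson and Leonard [2]), odd squares and their doubles (Leck [17]), and products obtained by the method of Horton and Nonay [12].

**Trees.** Gronau, Mullin and Rosa [9] conjectured that $K_n$ has an ODC by every $n$-vertex tree other than the four-vertex path. Small trees and some classes of small diameter are known. Montgomery, Pokrovskiy and Sudakov [18] proved an approximate version when $n$ is a power of two. The strongest general result we know is due to Müyesser and Pokrovskiy [19]. It covers bounded-degree trees when $n$ is a large power of two, apart from explicit exceptions that include the path.

Our results have no arithmetic restriction on $n$.

**Theorem 1.** For every $\alpha>0$ there are $c>0$ and $n_0$ such that the following holds. If $T$ is a tree on $n\ge n_0$ vertices with at least $\alpha n$ non-leaves and maximum degree at most $cn$, then $K_n$ has an ODC by $T$.

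**Theorem 2.** For every sufficiently large $n$, the complete digraph on $n$ vertices decomposes into $n$ directed $(n-1)$-cycles, any two of which share exactly one undirected edge.

A tree of maximum degree $\Delta\ge2$ has at least $(n-2)/(\Delta-1)$ non-leaves. A random labelled tree has, with high probability, $(1-1/e+o(1))n$ non-leaves and maximum degree $O(\log n)$. So Theorem 1 covers Hamiltonian paths, all large bounded-degree trees and almost all labelled trees. We do not treat small $n$ or the remaining trees.

**Method.** We build on three devices used by Chee, Zhang and Zhang [5] to construct Armstrong codes:

- a base object is developed cyclically, subject to two difference conditions;
- points are matched by reflections $x\mapsto\kappa-x$;
- a block of size four is read as two pages together with the edge they share.

The first and third have earlier roots in ODC theory [8]. We use the first two to build most of each page. We then complete the pages non-cyclically, using blocks of size four or five supplied by a theorem of Keevash. Finishing with a design theorem follows the solution of the Oberwolfach problem [7], and the dichotomy between leaves and bare paths follows Krivelevich [16].

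## 2. Tools

A multipartite graph is *balanced* if each vertex has equally many neighbours in all the other parts. Besides the Chernoff and McDiarmid inequalities, we use three known results.

**(K)** (Keevash [14, Theorem 1.7], special case.) For $q\ge3$ and $p>0$ there are $h_0$ and $\xi>0$ such that the following holds for large $m$. Let $G$ be a balanced $q$-partite graph in which, for $0\le j\le h_0$, any $j$ vertices outside a part have $(p^j\pm\xi)m$ common neighbours in that part. Then the edges of $G$ decompose into copies of $K_q$.

**(B)** (The blow-up lemma [15], with the codegree criterion for regularity [1].) For $q\ge2$ and $p>0$ there is $\xi>0$ such that the following holds for large $m$. Let $G$ be $q$-partite with parts of size $m$. Suppose that, for any two parts, each vertex of the first has $(p\pm\xi)m$ neighbours in the second, and all but $\xi m^2$ pairs in the first have $(p^2\pm\xi)m$ common neighbours in the second. Then $G$ has a $K_q$-factor.

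**(M)** (Kahn [13, Theorem 1.2].) For all $k$ and $\eta>0$ there is $\zeta>0$ such that the following holds. Suppose a hypergraph with edges of size at most $k$ has nonnegative edge weights of total $W$, with weight at most $1$ through each vertex and at most $\zeta$ through each pair. Then it has a matching of size at least $(1-\eta)W$.

In our graphs a few pairs of vertices have no common neighbours in some part, so we need an extension of (K). Its balancing step is in the spirit of [3].

**Lemma 3.** For $q\ge4$, $p\in(0,1)$ and $\Lambda$ there are $h$ and $\gamma>0$ such that the following holds for large $N$. Let $G$ have parts $V_1,\dots,V_q$ of size $N$, with every vertex having exactly $r$ neighbours in each other part. Let some non-adjacent pairs be called *conflicts*, with each vertex in at most $\Lambda$ conflicts. Suppose that every conflict-free set of $j\le h$ vertices outside a part has $(p^j\pm\gamma)N$ common neighbours in that part. Then $G$ has a $K_q$-decomposition.

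*Proof.* Choose a large prime $M$, then $h\ge\max(h_0,qM)$, and then $\gamma$ small. Put $m=N/M$. Until Step 3, implicit constants may depend on $M$.

Split each $V_a$ at random into cells $V_{a\mu}$, $\mu\in\mathbb F_M$. For $\pi\in\mathbb F_M^q$ put $U_\pi=\bigcup_aV_{a\pi_a}$. By concentration we may assume that:

- each conflict-free set of $j$ vertices outside $V_a$, with $0\le j\le h$, has $(p^j\pm2\gamma)m$ common neighbours in each $V_{a\mu}$;
- each $U_\pi$ contains at most $q\Lambda m/M$ conflicts.

Let $\mathcal C=\{(x+ay)_{a=1}^q:x,y\in\mathbb F_M\}$. In any two coordinates, each pair of values occurs exactly once in $\mathcal C$.

*Greedy embedding.* Let $\gamma'\ge\gamma$ be small. Suppose we are given $O(\gamma'N^2)$ graphs on at most $qM+1$ vertices. Each vertex has a prescribed cell, and adjacent vertices belong to different parts. Each graph may have two *roots* with prescribed images; these are non-adjacent and have no common neighbour. Suppose each vertex of $G$ is prescribed $O(\gamma'N)$ times. Then the graphs embed edge-disjointly in $G$, with union of maximum degree $O(\sqrt{\gamma'}N)$.

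Indeed, embed the non-roots one at a time. Avoid used edges, earlier vertices of the same copy and their conflicts, and the $O(\sqrt{\gamma'}N)$ vertices already used $\sqrt{\gamma'}N$ times as non-roots. The embedded neighbours of the next vertex are conflict-free. So it has at least $p^hm/2$ candidates, of which only $O(\sqrt{\gamma'}N)$ are excluded. This also works if a graph of maximum degree $O(\gamma'N)$ has already been removed.

*Step 1: equalising edge counts.* For $a\ne b$ put
$$f_{ab}(\mu,\nu)=e(V_{a\mu},V_{b\nu})-\lfloor pm^2\rfloor=O(\gamma N^2).$$
By regularity, $f_a(\mu)=\sum_\nu f_{ab}(\mu,\nu)$ does not depend on $b$, and $f=\sum_\mu f_a(\mu)$ does not depend on $a$. Hence there are integers $x_\pi=O(\gamma N^2)$ with
$$\sum_{\pi_a=\mu,\ \pi_b=\nu}x_\pi=f_{ab}(\mu,\nu)\qquad\text{for all }a\neq b\text{ and }\mu,\nu .$$
To find them, set $x_\pi=0$ when $\pi$ has at least three nonzero entries. Use the $\pi$ with two nonzero entries to satisfy the equations with $\mu,\nu\ne0$. Use those with one nonzero entry to obtain the sums $f_a(\mu)$ for $\mu\neq0$, and use $\pi=0$ to obtain the total $f$. The other equations follow by subtraction.

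Add a common integer of size $O(\gamma N^2)$ to make all $x_\pi$ nonnegative. Greedily remove $x_\pi$ copies of $K_q$ from each $G[U_\pi]$. Now any two cells in different parts span the same number $e_0$ of edges.

*Step 2: equalising degrees.* Fix a cell $V_{a\mu}$ and give its vertices nearly equal integers $t_v$ summing to $e_0$. For $b\ne a$ put
$$z_v(b,\nu)=\deg(v,V_{b\nu})-t_v=O(\sqrt\gamma N).$$
Then $\sum_vz_v=0$, and $\sum_\nu z_v(b,\nu)$ does not depend on $b$.

For $\pi$ with $\pi_a=\mu$, let $u_\pi(b,\nu)=\mathbf 1[\pi_b=\nu]$. Consider those $\pi$ with at most one nonzero entry outside coordinate $a$. Their vectors $u_\pi$ form a basis of the lattice of integer vectors whose sums over $\nu$ do not depend on $b$. In this basis $z_v=\sum_\pi z_{v\pi}u_\pi$, where $z_{v\pi}=O(\sqrt\gamma N)$ and $\sum_vz_{v\pi}=0$.

Define a gadget as follows. Take a complete $q$-partite graph with one vertex for each cell, decomposed into the cliques indexed by $\pi+\mathcal C$. Split the vertex $(a,\mu)$ into two roots $v,v'$, where $v$ keeps the clique $\pi$ and $v'$ keeps the others. The gadget is $K_q$-decomposable. Its degree vectors are $u_\pi$ at $v$, $\mathbf1-u_\pi$ at $v'$, and $\mathbf1$ elsewhere.

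For each cell and each $\pi$, pair the positive units of the numbers $z_{v\pi}$ with the negative units. Remove one gadget for each pair, with $v$ at the positive unit and $v'$ at the negative one. Greedy embedding applies with $\gamma'=\sqrt\gamma$. Now each vertex has equal degrees into all cells outside its part, and has lost $O(\gamma^{1/4}N)$ edges in total.

*Step 3: removing conflicts.* The remaining graphs $G[U_\pi]$, $\pi\in\mathcal C$, are balanced and partition the remaining edges. Fix one of them. At most $2q\Lambda m/M$ of its vertices lie in a conflict inside $U_\pi$. Take these vertices $v$ in turn, find a $K_{q-1}$-factor in the current neighbourhood of $v$, remove the resulting copies of $K_q$, and delete $v$.

Each such operation preserves balance and removes at most $q-1$ edges at any other vertex. Thus, for $j\le\max(h_0,3)$, conflict-free $j$-sets always have $(p^j\pm\xi')m$ common neighbours in each other part. Here $\xi'$ is as small as we wish, by the choice of $M$ and then $\gamma$. The parts of the neighbourhood of $v$ have equal sizes, and no neighbour conflicts with $v$. So (B) supplies each required factor. When no conflicts remain, (K) completes the decomposition. ∎

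## 3. Preparations

We prove Theorems 1 and 2 together. Let $F$ be either the tree $T$, rooted at a non-leaf and oriented away from the root, or the directed $(n-1)$-cycle. For the cycle put $\alpha=1/2$. Choose constants from right to left so that
$$1/n\ll c\ll\eta\ll1/L\ll\tau\ll p\ll\alpha ,$$
with $L$ an integer. Constants in $O(\cdot)$ are absolute, while those in $O_L(\cdot)$ may depend on $L,\tau,p$.

### 3.1 Cyclic development

Put $N=n$, unless $F$ is the cycle and $n$ is even. In that case put $N=n-1$ and add a point $\infty$ and a page $\infty$. All other points and pages are indexed by $\mathbb Z_N$. Write $|x|$ for the distance from $x$ to $0$ in $\mathbb Z_N$.

We will construct an injective labelling $\psi$ of most of $F$. Page $i$ will contain the translate of the labelled graph by $i$. Elements of $\mathbb Z_N$, when used as labels, are called *positions*.

Two edges form a *pair* if their images are $\{x,x+d\}$ and $\{x,x+d\}+e$. The pair has *length* $|d|$ and *shift* $|e|$. Suppose neither is $0$ or $N/2$. Then the translates of the pair put each edge of length $|d|$ into exactly two pages. This gives a bijection between those edges and the page pairs $\{i,i+e\}$.

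When $n$ is even, some *special edges* are left unpaired.

- **Tree.** One edge at the root gets difference $N/2$. Its translates match the edges of length $N/2$ with the page pairs $\{i,i+N/2\}$.
- **Cycle** (compare [4]). One two-edge path gets labels $a\to\infty\to a+1$, and a disjoint arc gets difference $-1$. Page $\infty$ consists of all arcs $x\to x+1$. This matches the edges at $\infty$ with the page pairs $\{i,i+1\}$, and the edges of length $1$ with the page pairs $\{i,\infty\}$.

Call the lengths and shifts $0$ and $N/2$ *forbidden*, and also $1$ when $\infty$ is present. Forbidden values are never counted as unused. In every case,

> (∗) the number of allowed lengths and the number of allowed shifts both equal half the number of non-special edges of $F$.

### 3.2 Cutting $F$

**Lemma 4.** There is a set $S$ of $O(n/L)$ vertices, containing the ends of the special edges, such that the components of $F-S$, called *pieces*, have the following properties.

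1. Each piece is a tree on at most $L$ vertices. It has exactly one arc from $S$, whose tail is its *entry*, and at most one arc to $S$, whose head is its *exit*. If both arcs exist, they meet the piece at different vertices.
2. The *virtual arcs* from entry to exit, one for each piece with an exit, are vertex-disjoint from each other and from the special edges.
3. Each isomorphism type of piece, with its attachments marked, occurs an even number of times.

*Proof.* For the cycle, take an even number of disjoint subpaths with $L+2$ vertices that avoid the special edges and their ends, and cover all but $O(L)$ vertices. Their interiors are the pieces.

For the tree, repeatedly select a lowest vertex whose remaining subtree has more than $L$ vertices, and delete that subtree. Put the selected vertices, the root and the ends of any special edge into $S$. Close $S$ under lowest common ancestors, which at most doubles its size. Each component of $F-S$ now has at most one arc to $S$.

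For each component with such an arc, let $w_1,\dots,w_j$ be the path from its top vertex to the tail of that arc. Add the whole path to $S$ if $j\le3$, and otherwise add $w_1$ and $w_j$. This gives properties 1 and 2. Finally, move into $S$ one piece of each type that occurs an odd number of times. This adds $O_L(1)$ vertices. ∎

Call half the pieces of each type *first* and the other half *second*. Later we match each first piece with a second piece of the same type, its *mirror*, by an isomorphism $v\mapsto v'$.

Put $\beta=\alpha/200$. Call a directed path *bare* if all its vertices have degree two in $F$. At least one of the following holds, and we fix one that does.

- **Leaf case:** $F$ has $\beta n$ vertex-disjoint pendant edges.
- **Path case:** $F$ has $\beta n$ vertex-disjoint bare paths with $20$ vertices.

The cycle is in the path case. If a tree is not in the leaf case, then fewer than $\beta n$ vertices have a leaf child. Consequently, fewer than $\beta n$ have two or more non-leaf children. Mark these two kinds of vertices and the root. The unmarked non-leaves form at most $2\beta n+1$ bare paths, and these contain at least $\alpha n/20-(2\beta n+1)\ge\beta n$ disjoint $20$-vertex paths.

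At most $|S|$ of the disjoint edges or paths meet $S$. By symmetry, the first pieces contain at least $\beta n/4$ disjoint edges or paths of the relevant kind.

Put $r=\lfloor pN\rfloor$ and $t=\lfloor10\tau N\rfloor$. We choose *sites*, whose labelling will be postponed.

**Leaf case.** Choose $r$ of these pendant edges in first pieces. They are the sites of type $+$, and their mirrors will have type $-$. The *interior* of a site is its leaf, and its *anchor* is the label of the parent.

**Path case.** Let $\omega_0=0$, $\omega_1=1$, $\omega_2=-1$, with indices in $\mathbb Z_3$. A site of type $(\sigma,k)$, where $\sigma=\pm$, is a bare path whose initial and final vertices will be labelled
$$x+\sigma\omega_k\quad\text{and}\quad x+\sigma\omega_{k+1}$$
for some $x$, its *anchor*. In the middles of distinct $20$-vertex paths in first pieces, choose:

- for each $k$, exactly $r$ *short* sites of type $(+,k)$, with two edges each;
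- $t$ *long* sites of type $(+,0)$, with seven edges each.

The mirror of a site of type $(+,k)$ will have type $(-,k)$. Also reserve six further *spare* $20$-vertex paths, in six different first pieces.

### 3.3 A pseudorandom colouring

We colour three separate spaces: the positions, the lengths and the shifts. A residue $x$ represents the position $x$, or the length or shift $|x|$. Each space has the colour *ordinary*. The other colours, with their intended densities in $\mathbb Z_N$, are as follows.

| Space | Leaf case | Path case |
|---|---|---|
| positions | $A_\sigma$: $p+\tau$ | $A_{\sigma k}$: $p+11\tau$ (tiles) |
| positions | $Y_\sigma$: $p-2\tau$ | $Y_{\sigma k}$: $p$ |
| lengths | $D$: $p-\tau$ | $D_\sigma$: $p+11\tau$ (tiles) |
| shifts | $E$: $p-\tau$ | $E_{\sigma k}$: $p$ |

Tiles occur only in the path case. A tile of colour $A_{\sigma k}$ with centre $x$ covers the positions $x+\sigma\omega_k$ and $x+\sigma\omega_{k+1}$. A tile of colour $D_\sigma$ with centre $x$ covers the lengths $x-1,x,x+1$ and is called a *block*.

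To place tiles, flag every position and length independently with probability $1/2$. A flagged element with no other flag within distance $2$ is a *candidate*. This has probability $1/32$, except that we disallow lengths within $10$ of $0$ or $N/2$. Each candidate independently becomes the centre of a tile of a random colour, or of no tile. The tiles are disjoint.

In both cases, every allowed element not covered by a tile then receives an independent random non-tile colour. These elements and the tiles are called *items*. Each item independently receives *grade* $1$, $2$ or $3$, with probabilities $\tau/4$, $\tau/4$ and $1-\tau/2$. Each non-ordinary length or shift item also receives a uniformly random sign.

A *class* consists of all items of one colour, or of one colour and grade. We regard it as a subset of $\mathbb Z_N$ by these rules:

- a tile is represented by its centre;
- a signed item contributes only the representative with its sign;
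- an ordinary length or shift contributes both representatives.

Each class $X$ has a constant density $\rho_X>0$, with $\Pr(x\in X)=\rho_X$ for all but $O(1)$ residues $x$. Since $p$ is small, we can choose the colour probabilities to give the densities in the table.

Put $\lambda=0$ in the leaf case and $\lambda=6$ in the path case. Whether $x\in X$ depends only on choices made within distance $\lambda/2$ of the element that $x$ represents.

Fix $H$ large in terms of $L$ and $p$. A *system* is a list of at most $H$ conditions $f(\mathbf x)\in X_f$ in at most $H$ variables over $\mathbb Z_N$. Here $X_f$ is a class, and $f$ is an affine form with an arbitrary constant term. Its linear part is a nonzero integer vector with entries in $[-H,H]$.

Two conditions in the same space, with forms $f$ and $g$, are *close* if $f-g$ is a constant $b$ with $|b|\le\lambda$. For lengths and shifts we also allow $f+g$ in place of $f-g$. They are *coincident* if this holds with $b=0$.

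**Lemma 5.** There is a colouring for which the following hold, uniformly over all systems.

(a) If no two conditions are close, the proportion of $\mathbf x$ satisfying the system is $\prod_f\rho_{X_f}+o(1)$.

(b) Suppose no two conditions are coincident, and no condition with a tile class is close to another condition. Then this proportion is at least some $\theta>0$ that depends only on the number of conditions and the least density involved.

*Proof.* Each of the $O(N)$ independent choices changes the proportion by $O_L(1/N)$. There are polynomially many systems. By McDiarmid's inequality, with high probability every proportion is within $N^{-1/3}$ of its expectation.

For all but an $O_L(1/N)$ proportion of $\mathbf x$, non-close conditions in the same space concern elements more than $\lambda$ apart. Independence gives (a), and also (b) in the leaf case.

For (b) in the path case, group the conditions into the components of the closeness relation. Different groups are independent for such $\mathbf x$. A group of $j\ge2$ conditions concerns distinct elements and non-tile classes. With probability at least $8^{-j}$ there is no flag within distance $1$ of these elements. Given this, the conditions hold independently, each with probability at least its density. ∎

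Fix such a colouring. A form takes any given value on a proportion at most $C/N$ of all $\mathbf x$, where $C$ bounds its coefficients. So (b) has the following consequence.

**Greedy rule.** A system as in (b) has a solution using distinct, previously unused items, provided that at most $\theta'N$ items of its classes have been used. Here $\theta'>0$ depends only on the number of conditions, their coefficients and the least density involved. We may also avoid boundedly many further values of each variable.

## 4. The partial labelling

We now label everything except the interiors of the leaf sites or short sites. All labelled non-special edges will be paired. No position, length or shift will be used twice.

### 4.1 Labelling $S$

Prescribe the difference $+1$ on the virtual arcs of first pieces and $-1$ on those of second pieces. Treat the path through $\infty$, if present, as one arc of difference $+1$. These arcs and any remaining special edge are disjoint and have prescribed differences.

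Add the virtual arcs to $F[S]$ and contract all arcs of prescribed difference. The result $Q$ is a tree or a directed cycle. It has an even number of edges, by (∗) and Lemma 4(3). We label $S$ using only ordinary items of grade 1. Only $O(N/L)$ items are needed and $1/L\ll\tau$, so the greedy rule remains available for systems of absolutely bounded size.

**If $Q$ is a tree,** first label the node containing the root, by the greedy rule. The edges of a connected graph of even size can be partitioned into two-edge paths. Order such paths in $Q$ so that each meets the previously labelled subtree in exactly one node.

Traverse the next path from one end to the other, and give both edges the same new difference $x$. They form a pair of length $|x|$ and shift $|x+\text{const}|$. The labels in the two new nodes have the form $jx+\text{const}$, for two different values $j\in\{\pm1,\pm2\}$. Two labels within a node differ by a nonzero constant. So the greedy rule supplies $x$.

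**If $Q$ is a cycle,** it has $2m$ arcs with $m\ge5$. Label the tail of the first arc $x_1$, and give the arcs the successive differences
$$x_2,\,-x_1,\,x_3,\,-x_2,\,\dots,\,x_1,\,-x_m .$$
These sum to zero, as do the prescribed differences, so the labelling is consistent. Pair the arcs with differences $x_j$ and $-x_j$. Up to constants, and with indices modulo $m$, the positions are $x_j$ and $x_j+x_{j+1}$, the lengths are $x_j$, and the shifts are $x_{j+1}-x_{j-1}$. No two of these forms are coincident.

Choose $x_1,\dots,x_m$ in order. At step $j$, apply the greedy rule to the boundedly many forms that become determined. Also avoid any value of $x_j$ that would make two undetermined forms coincident. In such a pair, one form involves $x_j$ and the two share an unassigned variable. So there are $O(1)$ such pairs, and each excludes $O(1)$ values.

### 4.2 Bundles

A *bundle* is a first piece together with its mirror. If their entries have labels $a$ and $a'$, the *keys* of the bundle are $\pm a,\pm a',\pm(a+a'),\pm(a-a')$. We choose the mirrors so that
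$$\text{each residue is a key of }O_L(\sqrt c\,N)\text{ bundles.}\tag{1}$$

To do this, note that each residue labels the entry of at most $cn$ pieces. Match the pieces greedily, avoiding values of $a+a'$ and $a-a'$ that have already occurred $\sqrt c\,N$ times. There are $O(1/\sqrt c)$ such values, and they exclude $O(\sqrt c\,N)$ partners of a given piece. So only $O(\sqrt c\,N)$ pieces of each type are left over. Matching these arbitrarily gives (1).

For each bundle put $\kappa=a+a'$ and impose
$$\psi(v')=\kappa-\psi(v).$$
This already holds for the entries, and for the exits, whose labels are $a+1$ and $a'-1$. Pair each edge $uv$ meeting the first piece with its mirror. This pair has length $|\psi(v)-\psi(u)|$ and shift $|\kappa-\psi(u)-\psi(v)|$, and its two arcs have opposite differences.

Delete the site interiors from the first piece. In the path case, also identify the two ends of each site. The result is a tree. Give each of its vertices $v$ a variable $x_v$, which is its label or, at a site, its anchor. The *system of the bundle* requires that:

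- $x_v$ and $\kappa-x_v$ are ordinary positions, except that at a site they lie in the $A$-classes of the types of the site and its mirror;
- for each non-site edge meeting the first piece, the length and the shift are ordinary.

To *label the bundle* is to choose a solution that uses distinct unused items.

Every form has a coefficient $\pm1$. Forms in the same space have different linear parts, even up to sign for lengths and shifts. This uses Lemma 4(1) and the fact that path sites are not adjacent to $S$. In particular, no two conditions are close.

Two forms of a bundle have proportional linear parts only if they are among
$$x_v,\qquad\kappa-x_v,\qquad\pm(x_v-b),\qquad(\kappa-b)-x_v,$$
where the last two occur when $v$ has a neighbour in $S$, with label $b$. Since $b\in\{a,a+1\}$, we obtain:
$$\text{two such forms satisfy }g=\pm f+b^*,\text{ with }b^*\text{ within distance }2\text{ of a key.}\tag{2}$$

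### 4.3 Labelling almost all bundles

In the path case, set aside the six bundles containing spare paths.

**Lemma 6.** All but $\eta N$ of the other bundles can be labelled simultaneously with items of grade 3.

*Proof.* The table gives the number of items of each colour (supply) and an upper bound on the number of conditions requiring it (demand). Entries are multiples of $N$, up to $o(N)$.

| Colour | Leaf supply | Leaf demand | Path supply | Path demand |
|---|---|---|---|---|
| each $A$-colour | $p+\tau$ | $p$ | $p+11\tau$ | $p+10\tau$ |
| ordinary positions | $1-4p+2\tau$ | $1-4p$ | $1-18p-132\tau$ | $1-18p-160\tau$ |
| ordinary lengths | $\frac12-p+\tau$ | $\frac12-p$ | $\frac12-6p-66\tau$ | $\frac12-6p-70\tau$ |
| ordinary shifts | $\frac12-p+\tau$ | $\frac12-p$ | $\frac12-6p$ | $\frac12-6p-70\tau$ |

Here we used that the sites have $4r$ vertices and $2r$ edges in the leaf case, and $18r+16t$ vertices and $12r+14t$ edges in the path case. Restricting to grade 3 loses at most $(\tau/2+o(1))N$ items of each colour. So supply still exceeds demand. For the rest of the proof, all classes have grade 3.

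For a bundle $B$ with $k$ variables and a condition $f$ of $B$, define
$$w_B(\mathbf x)=N^{-k}\prod_{g}\frac{\mathbf1[g(\mathbf x)\in X_g]}{\rho_{X_g}},\qquad \phi_f(z)=N\sum_{\mathbf x:f(\mathbf x)=z}w_B(\mathbf x),$$
where the product is over the conditions of $B$. Then $\phi_f=O_L(1)$. By Lemma 5(a), $\sum_{\mathbf x}w_B(\mathbf x)=1+o(1)$.

Form a hypergraph whose vertices are the bundles and the items. Each solution $\mathbf x$ for $B$ gives an edge of weight $w_B(\mathbf x)$, consisting of $B$ and the items used. Edges have size $O(L)$.

*Weights through vertices.* Fix a class $X$. Let $\Phi$ be the set of all conditions requiring $X$, and put $u=\mathbf1_X/\rho_X$. Say that two bundles *clash* if a key of one is within distance $10$ of a key of the other.

Suppose $f,f'\in\Phi$ belong to bundles that do not clash. Combine their systems by setting $f=f'=z$, eliminating one variable from each and keeping the condition $z\in X$ only once. Conditions from different bundles could be close only if both depend on $z$ alone, and this is ruled out by (2). Lemma 5(a) therefore gives
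$$\mathbb E_z\,\phi_f(z)\phi_{f'}(z)=1/\rho_X+o(1),$$
where $z$ is uniform in $\mathbb Z_N$. The averages of $\phi_fu$, $\phi_{f'}u$ and $u^2$ are also $1/\rho_X+o(1)$. Hence $\mathbb E_z(\phi_f-u)(\phi_{f'}-u)=o(1)$.

By (1), only $O_L(\sqrt c\,N^2)$ pairs $f,f'$ come from clashing bundles. Consequently
$$\mathbb E_z\Big(\frac1N\sum_{f\in\Phi}\phi_f(z)-\frac{|\Phi|}Nu(z)\Big)^2=O_L(\sqrt c).$$
The weight through an item is at most the sum of $N^{-1}\sum_f\phi_f(z)$ over its one or two representatives $z$. The corresponding sum of $|\Phi|u(z)/N$ is at most $1$, because supply exceeds demand. By Cauchy–Schwarz, the total excess over $1$ of the weights through vertices is $O_L(c^{1/4}N)$.

*Weights through pairs.* A bundle and an item have common weight $O_L(1/N)$. Now fix two items. Two forms with non-proportional linear parts take prescribed values on an $O(N^{-2})$ proportion of all $\mathbf x$. Such pairs of forms contribute $O_L(1/N)$ over all bundles. By (1) and (2), proportional forms can give the two items in only $O_L(\sqrt c\,N)$ bundles, each of which contributes $O_L(1/N)$. So every pair has weight $O_L(\sqrt c)$.

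Discard the solutions that repeat an item, which have total weight $O_L(1)$. Then scale down the weights at each overloaded vertex in turn. The remaining total weight is at least the number of bundles minus $O_L(c^{1/4}N)$. Since $c\ll\eta,1/L$, the lemma follows from (M), applied with $\eta/2$. ∎

### 4.4 The remaining bundles and the small shifts

Label the at most $\eta N$ bundles left by Lemma 6 with items of grade 2. The greedy rule applies because no such item has yet been used and $\eta\ll1/L$.

In the path case, we use the six bundles set aside to ensure that none of the shifts $1,\dots,6$ remains unused. Take one bundle for each $e\in\{1,\dots,6\}$. If $e$ is used or forbidden, label the bundle as above.

Otherwise, let $w,u,v,\tilde w$ be the four middle vertices of its spare path. Substitute $x_v=\kappa-e-x_u$ and drop the shift condition for $uv$, whose shift is now $e$. The positions of $u,v$ and their mirrors are
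$$x_u,\quad\kappa-e-x_u,\quad\kappa-x_u,\quad x_u+e.$$
These four conditions are ordinary and no two are coincident. The length of $uv$ has linear part $-2x_u$. The forms for $wu$ and $v\tilde w$ involve the different variable pairs $\{x_w,x_u\}$ and $\{x_u,x_{\tilde w}\}$. So the greedy rule still applies in grade 2.

### 4.5 The long sites

This step concerns only the path case. Its purpose is to make the unused lengths a union of blocks.

No block has been used so far, and by (∗) exactly $6r+7t$ lengths are unused. Call an unused length *stray* if it lies in no block. The number of stray lengths is congruent to $t$ modulo $3$, and it equals $(4\tau+o(1))N<t$. Break up some blocks, declaring their lengths stray, until there are exactly $t$ stray lengths. The broken blocks are no longer available as items. Assign one stray length to each long site in a first piece.

Consider such a site, with ends labelled $s$ and $s+1$. Represent its stray length by a residue $d\notin\{0,1\}$. For a new variable $x$, label its vertices $s+z_0,\dots,s+z_7$, where
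$$(z_0,\dots,z_7)=(0,\ x,\ x+d,\ 4x+2d-1,\ 5x+2d-2,\ 6x+2d-1,\ 3x+d-1,\ 1).$$
Label the mirror site by reflection. With $y=1-d-3x$, the successive differences are
$$x,\quad d,\quad-y,\quad x-1,\quad x+1,\quad y-1,\quad y+1 .$$
So if $x,y\in D_+$, the seven pairs use the stray length and two whole blocks.

Require also that the twelve new positions lie in $Y_{+0}$, and that the seven shifts $\kappa-2s-z_{j-1}-z_j$ lie in $E_{+0}$. We check the hypothesis of Lemma 5(b).

- The two block conditions have $x$-coefficients $1$ and $-3$.
- The positions have coefficients $\pm(1,1,4,5,6,3)$. Those with equal coefficients differ by $\pm d\ne0$.
- The shifts have coefficients $-(1,2,5,9,11,9,3)$. The two with equal coefficients differ by $\pm(d-1)\ne0$.

All classes involved have density at least $p$, and only $O(\tau N)$ of their items are used or broken by the end of this step. As $\tau\ll p$, the greedy rule labels all the long sites. The unused lengths now form exactly $2r$ blocks.

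## 5. Completing the pages

By (∗), the numbers of unused lengths and unused shifts are both $r$ in the leaf case and both $6r$ in the path case. There are $2r$ or $6r$ unused positions, respectively. For the cycle there is one additional unused position, which we discard.

For each type, let $A'_\sigma$ or $A'_{\sigma k}$ be the set of anchors of the $r$ unfinished sites of that type. Every $Y$-, $D$- and $E$-colour has $(p+O(\tau))N$ items, of which only $O(\tau N)$ are unavailable. We can therefore distribute all unused positions, all unused lengths (as blocks in the path case) and all unused shifts into sets $Y'$, $D'$ and $E'$, indexed like the colours, so that:

- each set has exactly $r$ elements;
- each unused length (or block) and each unused shift is represented exactly once, with one sign;
- each primed set, including each $A'$, differs from its colour class in $O(\tau N)$ elements.

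We now define multipartite graphs in which every part is a copy of $\mathbb Z_N$.

**Leaf case.** There is one graph, with parts $I_+,I_-,U,W$. For $i_\sigma\in I_\sigma$, $u\in U$ and $w\in W$, adjacency is given by
$$u-i_\sigma\in A'_\sigma,\qquad w-i_\sigma\in Y'_\sigma,\qquad w-u\in D',\qquad i_--i_+\in E'.$$

**Path case.** There is one graph for each sign $\sigma$, with parts $I_0,I_1,I_2,U,W$. Adjacency is given by
$$u-i_k\in A'_{\sigma k},\qquad w-i_k\in Y'_{\sigma k},\qquad w-u\in D'_\sigma,\qquad i_{k+1}-i_k\in E'_{\sigma k}.$$

Every vertex has exactly $r$ neighbours in each other part. Let two vertices *conflict* if their residues are within distance $\lambda$ and either both lie in $I$-parts or both lie in $U\cup W$. Each vertex has at most $40$ conflicts. Conflicting vertices are not adjacent, because every element $x$ of a set $D'$ or $E'$ has $|x|>\lambda$. In the path case this uses §4.4.

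For a conflict-free set of $j\le h$ vertices, the conditions on a common neighbour in another part, with primes removed, form a system with no close conditions. By Lemma 5(a), the set has $(p^j+O(h\tau))N$ common neighbours there. The constants $h,\gamma$ of Lemma 3 depend only on $p$, and $\tau\ll p$. So Lemma 3 decomposes each graph into copies of $K_4$ or $K_5$. We use these cliques to finish the pages.

**Leaf case.** For each clique $(i_+,i_-,u,w)$, add the edge $uw$ to pages $i_+$ and $i_-$.

The cliques through $i\in I_\sigma$ match $A'_\sigma+i$ bijectively with $Y'_\sigma+i$. So every unfinished site of page $i$ receives one leaf, and every free position of that page is used once. Page $i$ is therefore a copy of $F$.

Each edge of unused length corresponds to exactly one $U$–$W$ edge, and hence to one clique. Each page pair of unused shift corresponds to exactly one $I_+$–$I_-$ edge, and hence to one clique. So the cliques match these edges bijectively with these page pairs.

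**Path case.** For each clique $(i_0,i_1,i_2,u,w)$ in the graph of sign $\sigma$, and each $k$, add to page $i_k$ the path
$$u+\sigma\omega_k\ \to\ w\ \to\ u+\sigma\omega_{k+1}.$$
The cliques through $i\in I_k$ match $A'_{\sigma k}+i$ bijectively with $Y'_{\sigma k}+i$. So each short site of page $i$ is filled between its prescribed ends, with its own free position as the middle vertex. Page $i$ is therefore a copy of $F$.

Pages $i_k$ and $i_{k+1}$ both receive the edge $\{w,u+\sigma\omega_{k+1}\}$, in opposite directions. The three edges arising from a clique have the three lengths in the block centred at $|w-u|$. Thus each edge of unused length arises from exactly one clique and one $k$. The same is true of each page pair of unused shift.

In both cases, §3.1 accounts for all the other edges and page pairs. Every edge of $K_n$ therefore lies in exactly two pages, and the resulting map from edges to page pairs is a bijection. The pages form an ODC, which proves Theorem 1.

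When $F$ is the directed cycle, the two arcs of every pair in §4 have opposite differences. The edges arising from the special edges, and those added in this section, are also traversed once in each direction. So every arc of the complete digraph lies in exactly one page. This proves Theorem 2. ∎
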